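\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Wh}{\mathcal{W}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dy}{\,\mathrm{d}y}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
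\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Prescribed singular sets and a structure theorem]{Prescribed singular sets and a structure theorem for Lipschitz minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which sets occur as the singular set of a Lipschitz minimizer of an autonomous, strongly quasiconvex integral in dimension $n\geq 2$. Every closed set of Assouad dimension less than $n-1$ occurs, with a smooth and strongly polyconvex integrand, and a single such integrand produces all closed subsets of a hyperplane. The threshold $n-1$ is sharp: we prove that the singular set is always the union of a countably $(n-1)$-rectifiable set and a purely $(n-1)$-unrectifiable set. In particular, the porosity established by Kristensen and Mingione (2007) does not characterize singular sets. For smooth uniformly convex integrands there is no positive threshold, since random Cantor sets of arbitrarily small dimension are almost surely not singular sets.
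\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Minimizers of regular variational integrals $\int F(\nabla u)\dx$ may be singular when $u$ is vector valued. The first example with a smooth and uniformly convex integrand is due to Ne\v{c}as \cite{Necas}, and examples in low dimensions were given by \v{S}ver\'ak and Yan \cite{SY} and by Mooney and Savin \cite{MS}. What survives is partial regularity: by a theorem of Evans \cite{Evans} (see also \cite{AF}), minimizers of strongly quasiconvex integrals are regular outside a closed null set. This leaves the problem of deciding which closed sets can be singular sets. Questions about their structure go back at least to Giaquinta's monograph \cite{Giaquinta}, and we refer to \cite{Mingione} for a survey.

The general results available concern size. In the convex case the singular set has Hausdorff dimension less than $n-2$. In the quasiconvex case, Kristensen and Mingione proved that the singular set of a Lipschitz minimizer is uniformly porous, and hence of dimension less than $n$ \cite{KM}. The dimension bound was recently extended to minimizers that are not Lipschitz by De Filippis, Kristensen, Mingione and Strong \cite{DKMS}.

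Far less is known in the opposite direction. The examples quoted above are singular at one point, or along a subspace if dummy variables are added. The same is true of the recent example of Guerra and Tione \cite{GT}, who found a Lipschitz minimizer of a smooth strongly polyconvex integral in the plane with an isolated singularity. They single out as a long-standing problem that of either improving the result of \cite{KM} or showing by examples that this is impossible. By comparison, for minimal surfaces in suitable smooth metrics it is known from the work of Simon \cite{Simon} and Liu \cite{Liu} that arbitrary closed subsets of a submanifold of the appropriate dimension are singular sets. There the metric may be adapted to the prescribed set, point by point. An autonomous integrand offers no such freedom.

The first objective of this paper, carried out in Section \ref{SecPrescribed}, is to prescribe the singular set nonetheless. We construct one smooth strongly polyconvex integrand, depending only on $n$ and on a number $\kappa>0$, for which the boundary of every open set satisfying a John condition with constant $\kappa$ is exactly the singular set of a Lipschitz minimizer. This covers every closed subset of a Lipschitz graph and every closed set of Assouad dimension less than $n-1$. No self-similarity is required.

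As in \cite{GT}, our minimizers have their gradient in the zero set of a nonnegative polyconvex integrand. The use of quadratic null Lagrangians to build an integrand around a given singular map goes back to \cite{SY}, and Lipschitz maps that vanish on a half-plane without creating rank-one connections were found by Iwaniec, Verchota and Vogel \cite{IVV}. The new difficulty is that the map has to follow different geometries at different places and scales, while its gradient keeps returning to the same compact set. This makes the range of the gradient branch, which obstructs the smoothness of the integrand. We separate the branches by adding components that solve a linear elliptic equation and record the nearby geometry.

In Section \ref{SecStructure} we show that in dimension $n-1$ and above singular sets are no longer arbitrary. The singular points at which a Lipschitz minimizer is differentiable along some hyperplane can be covered by countably many Lipschitz graphs. Consequently, the singular set consists of a countably $(n-1)$-rectifiable part and a purely $(n-1)$-unrectifiable part. This excludes porous sets such as the Sierpi\'nski carpet. To our knowledge it is the first restriction on the singular set, for general quasiconvex integrands, that does not follow from porosity.

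Section \ref{SecConvex} is devoted to the convex case, where a counting argument shows that the conclusion of Section \ref{SecPrescribed} fails even for sets of very small dimension. In Section \ref{SecThreshold} we combine these results and identify $n-1$ as the exact dimension below which the singular set can be prescribed at will. We do not characterize the singular sets of dimension at least $n-1$, and the target dimension in our construction is large.

\section{Preliminaries}

Let $n\geq2$ and let $\Omega\subseteq\R^n$ be open. We consider integrands $F\colon\R^{N\times n}\to\R$ with the following properties.
\begin{itemize}
\item[(H0)] $F$ is of class $C^2$.
\item[(H1)] $F''$ is bounded.
\item[(H2)] $F$ is strongly quasiconvex: there is $c>0$ such that, for all $z\in\R^{N\times n}$ and all $\varphi\in C_c^\infty(\R^n,\R^N)$,
\[
c\int|\nabla\varphi|^2\dx\leq\int\bigl(F(z+\nabla\varphi)-F(z)\bigr)\dx .
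\]
\end{itemize}
We call $F$ \textbf{strongly polyconvex} if $F(z)-\varepsilon|z|^2$ is a convex function of the minors of $z$ for some $\varepsilon>0$. This implies (H2).

\begin{definition}
A map $u\in\W^{1,\infty}_{\mathrm{loc}}(\Omega,\R^N)$ is a \textbf{Lipschitz minimizer} if
\[
\int_{U}F(\nabla u)\dx\leq\int_{U}F(\nabla u+\nabla\varphi)\dx
\]
for every open $U\Subset\Omega$ and every $\varphi\in\W^{1,2}_0(U,\R^N)$. Its \textbf{singular set} $\Sing u$ consists of the points of $\Omega$ having no neighbourhood in which $u$ is of class $C^1$.
\end{definition}

\begin{definition}
The \textbf{Assouad dimension} $\dim_{\mathrm A}\Sigma$ of $\Sigma\subseteq\R^n$ is the infimum of those $s$ for which there is $C$ such that, for all $x$ and all $0<r<R$, the set $\Sigma\cap B(x,R)$ can be covered by $C(R/r)^s$ balls of radius $r$.

A \textbf{Lipschitz graph} is the graph of a real Lipschitz function over some hyperplane. A set is \textbf{countably $(n-1)$-rectifiable} if it is contained in a countable union of Lipschitz graphs, and \textbf{purely $(n-1)$-unrectifiable} if it meets every Lipschitz graph in an $\mathcal H^{n-1}$-null set.
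\end{definition}

\begin{notation}
The letters $c,C$ denote positive constants that may change from line to line, and $\mathrm e_1,\dots,\mathrm e_n$ is the canonical basis of $\R^n$. For a unit vector $\nu$ we write $B^\nu(x,r):=\{y\in B(x,r):(y-x)\cdot\nu>0\}$ and
\[
\beta(u,x,r):=\inf_a\frac1r\sup_{B(x,r)}|u-a|,\qquad
\beta^\nu(u,x,r):=\inf_a\frac1r\sup_{B^\nu(x,r)}|u-a|,
\]
where $a$ ranges over all affine maps. A \textbf{blow-up} of $u$ at $x$ is a locally uniform limit of maps $y\mapsto(u(x+r_ky)-u(x))/r_k$ with $r_k\to0$.
\end{notation}

The next lemma collects the known regularity results needed in Section \ref{SecStructure}.

\begin{lemma}\label{known}
Let $F$ satisfy $\mathrm{(H0)}$--$\mathrm{(H2)}$ and let $L>0$. There are $\varepsilon_0,\gamma,C>0$ such that the following statements hold for minimizers with Lipschitz constant at most $L$.
\begin{itemize}
\item[(i)] A locally uniform limit of such minimizers is a minimizer.
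\item[(ii)] If $v$ is a minimizer in $\R^n$, $O$ is a half-space or the slab between two parallel hyperplanes, and $v$ agrees on $\partial O$ with an affine map $a$, then for all $r>0$
\[
\int_{O\cap B(0,r)}|\nabla v-\nabla a|^2\dx\leq\frac C{r^2}\int_{O\cap B(0,2r)}|v-a|^2\dx .
\]
\item[(iii)] If $u$ is a minimizer in $B(x,r)$ and $\beta(u,x,r)\leq\varepsilon_0$, then $x\notin\Sing u$.
\item[(iv)] If $v$ is a minimizer in $\R^n$ that is affine on $\nu^\perp$, and $\beta^\nu(v,0,R)\leq\varepsilon_0$, then $\beta^\nu(v,0,r)\leq C(r/R)^\gamma$ for $0<r<R$.
\end{itemize}
\end{lemma}

Part (i) follows from lower semicontinuity, by joining a competitor to the approximating minimizers in a thin layer. Parts (ii) and (iii) are Caccioppoli's inequality and the $\varepsilon$-regularity theorem \cite{Evans,AF}; for the boundary form of the former see \cite{Kronz,Beck}. Part (iv) is the excess decay at a flat boundary, for which we refer to Kronz \cite{Kronz}, Beck \cite{Beck} and Campos Cordero \cite[Section 5]{CC}. To obtain the form stated here, note that the affine map in the definition of $\beta^\nu$ can be made to agree with $v$ on $\nu^\perp$ at the cost of a factor $2$. By (ii) the $\LL^2$-excess of the gradient on $B^\nu(0,R/2)$ is then small, so it decays like a power of the radius. Since $v$ is Lipschitz, Poincar\'e's inequality and interpolation give a power decay of $\beta^\nu$.

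We finish this section with some notation for minors. For $v,w\in\R^n$ let $v\wedge w:=(v_iw_k-v_kw_i)_{i<k}$, and let $\M(z)$ be the vector of all $2\times2$ minors of a matrix $z$. All random variables in Section \ref{SecPrescribed} take finitely many values. For a random matrix $X$ we put $\|X\|^2:=\E|X|^2$ and
\[
\var X:=\|X-\E X\|^2,\qquad \cov X:=\E\,\M(X-\E X)=\E\,\M(X)-\M(\E X).
\]
Since $\M$ is quadratic,
\begin{equation}\label{covL2}
|\cov X-\cov Y|\leq C\bigl(\|X-Y\|^2+\|X-Y\|(\var Y)^{1/2}\bigr),
\end{equation}
and, if $|X|,|Y|\leq L$,
\begin{equation}\label{covP}
|\cov X-\cov Y|+|\var X-\var Y|\leq CL^2\,\PP(X\neq Y).
\end{equation}

\section{Minimizers with a prescribed singular set}\label{SecPrescribed}

Given an open set $D$ with $\emptyset\neq D\neq\R^n$, we write $d(x):=\dist(x,\R^n\setminus D)$.

\begin{definition}
Let $0<\kappa\leq1$. We say that $D$ is \textbf{$\kappa$-John at infinity} if for every $x\in D$ there is a $1$-Lipschitz curve $\gamma\colon[0,\infty)\to D$ with $\gamma(0)=x$ and $d(\gamma(t))\geq\kappa t$ for all $t$. The set $D$ need not be connected.
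\end{definition}

The main result of this section reads as follows.

\begin{theorem}\label{ThmA}
Let $n\geq2$ and $0<\kappa\leq1$. There exist $N$ and a nonnegative, strongly polyconvex $F\in C^\infty(\R^{N\times n})$, whose derivatives of each order $k\geq2$ are bounded, with the following property. For every $D\subset\R^n$ that is $\kappa$-John at infinity there is a Lipschitz map $u\colon\R^n\to\R^N$, smooth in $D$ and vanishing outside $D$, such that
\[
F(\nabla u)=0\quad\text{a.e.}\qquad\text{and}\qquad\Sing u=\partial D .
\]
In particular, $u$ is a Lipschitz minimizer.
\end{theorem}

\begin{corollary}\label{CorA}
Let $\Sigma\subset\R^n$ be closed and nonempty. If $\Sigma$ lies in a Lipschitz graph, or if $\dim_{\mathrm A}\Sigma<n-1$, then $\Sigma$ is the singular set of a Lipschitz minimizer of an integrand as in Theorem \ref{ThmA}. One integrand serves for all closed subsets of hyperplanes.
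\end{corollary}

\begin{proof}
Let $D:=\R^n\setminus\Sigma$. In both cases $\partial D=\Sigma$, so we only need the John condition. If $\Sigma$ lies in the graph of an $L$-Lipschitz function, vertical half-lines leading away from the graph give $\kappa=(1+L^2)^{-1/2}$.

Assume now that $\dim_{\mathrm A}\Sigma<s<n-1$. We claim that there are $R,\eta>0$ such that each $x\in D$ admits a point $y$ with
\[
|x-y|\leq R\,d(x),\qquad d(y)\geq2d(x),\qquad d\geq\eta\,d(x)\ \text{ on }[x,y].
\]
By scaling, let $d(x)=1$. The set $\{y\in B(x,R):d(y)<2\}$ has measure at most $CR^s$, and we fix $R$ so large that this is less than half the measure of $B(x,R)$. For $\eta<\frac18$, cover $\Sigma\cap B(x,R+1)$ by $C(R)\eta^{-s}$ balls of radius $\eta$ that meet $\Sigma$. The doubled balls are at distance at least $\frac12$ from $x$. Hence the points $y\in B(x,R)$ for which $[x,y]$ meets one of them form a set of measure at most $C(R)\eta^{n-1-s}$. The claim follows for small $\eta$.

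Iterating, we obtain a polygonal curve with vertices $x=x_0,x_1,\dots$. Its length up to $x_{k+1}$ is at most $2R\,d(x_k)$, and $d\geq\eta\,d(x_k)$ on $[x_k,x_{k+1}]$. Thus we can take $\kappa=\eta/(2R)$.
\end{proof}

\begin{remark}\label{RemExamples}
Adding integrands that act on separate groups of components, we also obtain finite unions of such sets, and hence all compact subsets of Lipschitz hypersurfaces. Theorem \ref{ThmA} applies to larger sets as well. If $E$ is a self-similar central Cantor set, the complement of $E^n$ is John at infinity: one moves a coordinate lying in a largest gap to the centre of that gap, and then moves two coordinates alternately to the centres of larger and larger gaps. The dimension of $E^n$ can be any number in $(0,n)$. We make no claim about uniqueness of the minimizers.
\end{remark}

The rest of this section contains the proof of Theorem \ref{ThmA}. We first give a criterion for a set of matrices to lie in the zero set of a suitable integrand, and then construct the components of $u$.

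\subsection{Polyconvex integrands vanishing on a given set}

A related extension result for smooth compact submanifolds is proved in \cite[Section 3]{GT}. The set $K$ below need not be a manifold.

\begin{proposition}\label{PropWell}
Let $\emptyset\neq K\subseteq\widehat K\subset\R^{N\times n}$ be bounded sets, and assume that:
\begin{itemize}
\item[(a)] there is $r>0$ such that for each $A\in K$ there is a smooth map $\Gamma_A$ on $B(A,r)$, with values in $\widehat K$, that is the identity on $K\cap B(A,r)$;
\item[(b)] there is $C$ such that $\var X\leq C|\cov X|$ for all random matrices $X$ with values in $\widehat K$.
\end{itemize}
Then there is a nonnegative, strongly polyconvex $F\in C^\infty(\R^{N\times n})$ that vanishes on $K$ and has bounded derivatives of each order $k\geq2$.
\end{proposition}

\begin{proof}
Cover $\overline K$ by finitely many balls $B(A_i,r)$ with $A_i\in K$. Take nonnegative $\chi_i\in C_c^\infty(B(A_i,r))$ such that $\sum\chi_i\leq1$, with equality on $K$, and let
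\[
G(z):=\sum_i\chi_i(z)|z-\Gamma_{A_i}(z)|^2+\Bigl(1-\sum_i\chi_i(z)\Bigr)|z-A_1|^2 .
\]
Then $G$ is smooth, vanishes on $K$, and is quadratic outside a bounded set.

Let $X$ be any random matrix with $\cov X=0$. By the definition of $G$ there is a random matrix $Y$ in $\widehat K$ with $|X-Y|^2\leq G(X)$. From (b) and \eqref{covL2} we get $\var Y\leq C\|X-Y\|^2$. Hence, for some $\varepsilon>0$,
\begin{equation}\label{Gvar}
\E\,G(X)\geq4\varepsilon\var X\qquad\text{whenever }\cov X=0 .
\end{equation}
We now define
\[
P(z):=\inf\bigl\{\E\,G(z+Y)-2\varepsilon\|Y\|^2:\ \E Y=0,\ \E\,\M(Y)=0\bigr\}.
\]
By \eqref{Gvar}, $0\leq P\leq G$. We record three further properties.

First, $P-2\varepsilon|\cdot|^2$ is polyconvex. Indeed, it equals $p(z,\M(z))$, where $p(z,m)$ is the infimum of $\E(G(X)-2\varepsilon|X|^2)$ under the constraints $\E X=z$ and $\E\,\M(X)=m$. These constraints can always be met, because the convex hull of the graph of $\M$ is the whole space \cite[Chapter 5]{Dacorogna}. The function $p$ is convex, nowhere equal to $+\infty$, and finite on that graph, so it is finite everywhere.

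Second, $P=G$ near $\overline K$. If $A\in K$ and $Y$ is admissible, then Taylor's formula, the boundedness of $G'''$ and \eqref{Gvar} give
\[
\E\,G(z+Y)-G(z)\geq\E\,G(A+Y)-G(A)-C|z-A|\|Y\|^2\geq(4\varepsilon-C|z-A|)\|Y\|^2 .
\]

Third, the distributional Hessian of $P$ is bounded; the argument is the one used for envelopes in \cite{BKK}. The function $P$ is an infimum of functions whose Hessians are at most $LI$ for a fixed $L$, and it is separately convex. If $P_\delta$ is a mollification of $P$ with an even kernel, then $LI-P_\delta''$ is positive semidefinite with diagonal entries at most $L$. Therefore $|P_\delta''|\leq C$, independently of $\delta$.

Finally, take a smooth cut-off $0\leq\chi\leq1$, equal to $1$ on $K$ and compactly supported in the interior of $\{P=G\}$, and put $F:=\chi G+(1-\chi)P_\delta$. Then $F\geq0$, $F=0$ on $K$, and the derivatives of $F$ of order $k\geq2$ are bounded. Moreover,
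\[
F-\varepsilon|\cdot|^2=\bigl(P_\delta-2\varepsilon|\cdot|^2\bigr)+\bigl(\varepsilon|\cdot|^2+\chi(G-P_\delta)\bigr).
\]
Up to a constant, the first bracket is an average of translates of a polyconvex function, so it is polyconvex. The second is convex for small $\delta$, since $\chi(G-P_\delta)\to0$ in $C^2$.
\end{proof}

\subsection{Coloured Whitney cubes}

From now on $D$ ranges over all sets that are $\kappa$-John at infinity. Every choice below is made once for each $D$, and constants depend only on $n$ and $\kappa$.

Let $T\geq200n$ be an integer, depending only on $n$, to be fixed in Lemma \ref{decode}. For a dyadic cube $Q$ with centre $x_Q$ and side $\ell_Q$ we write
\[
\xi_Q(x):=\frac{x-x_Q}{\ell_Q},\qquad B_Q(t):=B(x_Q,t\ell_Q).
\]
The \textbf{position} of a cube $R$ relative to $Q$ is the cube $\xi_Q(R)$. Let $\Wh=\Wh(D)$ be the family of maximal dyadic cubes with $d(x_Q)\geq10T\ell_Q$. These cubes partition $D$, and maximality gives $d(x_Q)\leq21T\ell_Q$. Thus $9T\ell_Q\leq d\leq22T\ell_Q$ on $B_Q(T)$, and for $Q,R\in\Wh$
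\begin{equation}\label{sizes}
B_Q(T)\cap B_R(T)\neq\emptyset\quad\Longrightarrow\quad\ell_R/\ell_Q\in\{\tfrac12,1,2\}.
\end{equation}
The \textbf{type} of the cube $2^k(z+[0,1)^n)$, where $z\in\Z^n$, is the pair $(k\bmod3,\ z\bmod5T)$.

\begin{lemma}\label{types}
If two distinct cubes $Q,R\in\Wh$ have the same type, then $B_Q(T)\cap B_R(T)=\emptyset$. Furthermore, let $Q,R\in\Wh(D)$ and $Q',R'\in\Wh(D')$ satisfy $x_R\in B_Q(T)$ and $x_{R'}\in B_{Q'}(T)$. If $Q,Q'$ have the same type and $R,R'$ have the same type, then $\xi_Q(R)=\xi_{Q'}(R')$.
\end{lemma}

\begin{proof}
If the balls in the first statement met, then $\ell_Q=\ell_R$ by \eqref{sizes}, and so $|x_Q-x_R|\geq5T\ell_Q$, a contradiction. In the second statement, \eqref{sizes} and the types give $\ell_R/\ell_Q=\ell_{R'}/\ell_{Q'}$. The vector $\xi_Q(x_R)-\xi_{Q'}(x_{R'})$ then belongs to $\frac{5T}2\Z^n$ and has length less than $2T$, so it vanishes.
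\end{proof}

Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B(0,1)$. Let $\zeta_Q:=\zeta(\xi_Q/n)$, which equals $1$ on $Q$ and is supported in $B_Q(2n)$, and let $m_Q:=\int\zeta_Q\dx=c\,\ell_Q^n$. Two distinct cubes of $\Wh$ are \textbf{adjacent} if their closures meet. For adjacent $R,R'$ choose a vector field $b_{RR'}\in C_c^\infty(B_R(6n),\R^n)$ with
\[
\dv b_{RR'}=\frac{\zeta_R}{m_R}-\frac{\zeta_{R'}}{m_{R'}} .
\]
This is possible because the right hand side has integral zero and compact support in that ball. We take $b_{RR'}=\ell_R^{1-n}\,b\circ\xi_R$, where $b$ depends only on the position of $R'$ relative to $R$.

The John condition is used only in the following lemma. Solving the divergence equation along John curves is a known technique; see \cite{ADM}.

\begin{lemma}\label{flux}
There are numbers $w_{RR'}$, belonging to a finite set that depends only on $n$ and $\kappa$, such that the field
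\[
\alpha:=\sum_{R,R'\ \mathrm{adjacent}}w_{RR'}\,\ell_R^n\,b_{RR'}
\]
satisfies $\dv\alpha\geq1$ in $D$.
\end{lemma}

\begin{proof}
Given $Q\in\Wh$, let $\gamma$ be a John curve starting at $x_Q$. It leaves each closed cube for good after a finite time. Put $R_0:=Q$. If $t_k$ is the last time at which $\gamma$ lies in $\overline{R_k}$, let $R_{k+1}$ be a cube whose closure contains $\gamma(t_k)$ and is visited after $t_k$. This defines an infinite chain of distinct cubes in which consecutive cubes are adjacent, and $\sum_k\dv b_{R_kR_{k+1}}=\zeta_Q/m_Q$.

Suppose that $R$ occurs in the chain of $Q$, so that $\gamma(t)\in\overline R$ for some $t$. Then $t\leq22T\ell_R/\kappa$. It follows that $|x_Q-x_R|\leq C\ell_R$ and $\ell_Q\leq C\ell_R$, and thus $Q\subset B_R(C)$. Define $w_{RR'}\ell_R^n$ provisionally as the sum of $2m_Q$ over all $Q$ in whose chain $R'$ directly follows $R$. These cubes are disjoint, so $0\leq w_{RR'}\leq C$. The corresponding field has divergence $2\sum_Q\zeta_Q\geq2$. If we round each $w_{RR'}$ down to a multiple of $\delta$, the divergence changes by at most $C(n)\delta$, and we choose $\delta$ so that this is at most $1$.
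\end{proof}

\begin{definition}
The \textbf{colour} of $R\in\Wh$ consists of its type and of the list of pairs $(\xi_R(R'),w_{RR'})$, with $R'$ adjacent to $R$. The \textbf{pattern} of $Q\in\Wh$ is the set of pairs $(\xi_Q(R),\text{colour of }R)$, where $R\in\Wh$ and $x_R\in B_Q(50n)$.
\end{definition}

Only finitely many colours and patterns occur as $D$ varies. Colours are denoted by $\sigma,\tau$, and $\Wh_\sigma$ is the family of cubes of colour $\sigma$. We put
\[
Z_\sigma:=\bigcup_{Q\in\Wh_\sigma}B_Q(5n),\qquad\chi_\sigma:=\frac{\sum_{Q\in\Wh_\sigma}\zeta_Q}{\sum_{Q\in\Wh}\zeta_Q}.
\]

We also need versions of $\alpha$ that avoid a given colour $\tau$. Fix a smooth nondecreasing function $\psi$ that vanishes on $[0,4n]$ and equals $1$ on $[5n,\infty)$. Let $\Phi_\tau(x):=x_Q+\psi(|\xi_Q(x)|)(x-x_Q)$ on $B_Q(5n)$ for $Q\in\Wh_\tau$, and $\Phi_\tau(x):=x$ in the rest of $D$. Then $\Phi_\tau$ is smooth and $\det\nabla\Phi_\tau\geq0$. By Piola's identity, the field $\alpha^\tau:=(\adj\nabla\Phi_\tau)\,\alpha\circ\Phi_\tau$ has divergence $(\det\nabla\Phi_\tau)(\dv\alpha)\circ\Phi_\tau$. As $n\geq2$, we obtain
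\begin{equation}\label{alphatau}
\alpha^\tau=0\ \text{ on }\bigcup_{Q\in\Wh_\tau}B_Q(4n),\qquad\dv\alpha^\tau\geq0\ \text{ in }D,\qquad\dv\alpha^\tau\geq1\ \text{ in }D\setminus Z_\tau .
\end{equation}

\subsection{An elliptic equation that records the pattern}

The purpose of the next construction is to make the pattern of a cube readable from the values of finitely many functions at any one nearby point. Let
\[
\varrho_\sigma:=\lambda\sum_{Q\in\Wh_\sigma}\ell_Q\zeta_Q,\qquad\varrho:=\sum_\sigma\varrho_\sigma .
\]
By \eqref{sizes}, on $B_Q(T)$ we have $\frac\lambda2\ell_Q\leq\varrho\leq C\lambda\ell_Q$ and $|\Delta\varrho|\leq C\lambda/\ell_Q$, where $C$ depends on $n$ but not on $T$. We fix $\lambda=\lambda(n)>0$ so that $\varrho|\Delta\varrho|\leq\frac12$. Then $0$ is a subsolution and $2\varrho$ is a supersolution of
\begin{equation}\label{massive}
h-\varrho^2\Delta h=\varrho_\sigma\qquad\text{in }D.
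\end{equation}
Solving Dirichlet problems on an exhaustion of $D$, we obtain a smooth solution $h_\sigma$ with $0\leq h_\sigma\leq2\varrho$. For $Q\in\Wh$, the function $H_{\sigma,Q}(\xi):=h_\sigma(x_Q+\ell_Q\xi)/\ell_Q$ satisfies
\begin{equation}\label{rescaled}
H-a^2\Delta H=a_\sigma\qquad\text{in }B(0,T),
\end{equation}
where $a$ and $a_\sigma$ are obtained from $\varrho$ and $\varrho_\sigma$ by the same rescaling. By interior estimates, the functions $H_{\sigma,Q}$ are uniformly bounded in $C^3(B(0,12n))$.

\begin{lemma}\label{decode}
One can choose $T$ and $c_0>0$, depending only on $n$, so that the following holds. If $Q\in\Wh(D)$ and $Q'\in\Wh(D')$ have the same colour but different patterns, then there is a colour $\sigma$ such that
\[
|H_{\sigma,Q}(\xi)-H_{\sigma,Q'}(\xi')|\geq c_0\qquad\text{for all }\xi,\xi'\in B(0,5n).
\]
\end{lemma}

\begin{proof}
After interchanging the cubes if necessary, there is a cube $R$, of colour $\sigma$ say, such that $(\xi_Q(R),\sigma)$ belongs to the pattern of $Q$ but not to that of $Q'$. By Lemma \ref{types}, no cube of $\Wh(D')$ of colour $\sigma$ has its centre in $B_{Q'}(T)$.

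The coefficient in \eqref{rescaled} satisfies $\lambda/2\leq a\leq C_1$, with $C_1$ independent of $T$. Since $H_{\sigma,Q}\geq0$, we have
\[
(-\Delta+4\lambda^{-2})H_{\sigma,Q}\geq\frac{a_\sigma}{a^2}\geq\frac{\lambda}{2C_1^2}\mathbf 1_{\xi_Q(R)}\qquad\text{in }B(0,100n).
\]
The Dirichlet Green function of $-\Delta+4\lambda^{-2}$ in this ball is positive, and $\xi_Q(R)$ belongs to a finite family of cubes that does not depend on $T$. By comparison, $H_{\sigma,Q}\geq2c_0$ on $B(0,5n)$ for some $c_0>0$ independent of $T$.

On the other hand, $H_{\sigma,Q'}$ solves \eqref{rescaled} with right hand side zero in $B(0,T/2)$, and it is at most $2C_1$. The function $8C_1T^{-2}(|\xi|^2+2nC_1^2)$ is a supersolution that dominates it on $\partial B(0,T/2)$. Hence $H_{\sigma,Q'}\leq C(n)T^{-2}$ on $B(0,5n)$, and we fix $T$ so that this is at most $c_0$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmA}}

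We define the maps and verify the two hypotheses of Proposition \ref{PropWell}.

\medskip\noindent
\textit{Step 1. Definition of the map.} In $D$, the components of $u=u_D$ are the following scalar functions, where $\sigma,\tau$ run over all colours and $1\leq i\leq n$:
\begin{itemize}
\item[(I)] $g_{\sigma,i}:=\sum_{Q\in\Wh_\sigma}\ell_Q\,\zeta\bigl(\xi_Q/(2n)\bigr)\,(\xi_Q)_i$;
\item[(II)] $f_{\sigma,i}:=\chi_\sigma\alpha_i$ and $f^\tau_{\sigma,i}:=\chi_\sigma\alpha^\tau_i$;
\item[(III)] $\sum_{Q\in\Wh_\tau}\ell_Q\,\zeta\bigl(\xi_Q/(6n)\bigr)\,(pq)(\xi_Q)$, where $p$ is a monomial of degree at most two and $q$ is one of $1$, $H_{\sigma,Q}$, $\partial_iH_{\sigma,Q}$.
\end{itemize}
Their number $N$ depends only on $n$ and $\kappa$. In a matrix of $\R^{N\times n}$, we denote the row corresponding to a component in (III) by $\langle pq\rangle_\tau$, omitting the index $Q$. By Lemma \ref{types}, the rows of $\nabla u$ satisfy
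\begin{equation}\label{plateau}
\langle pq\rangle_\tau=\nabla(pq)(\xi_Q)\qquad\text{on }B_Q(6n),\quad Q\in\Wh_\tau .
\end{equation}

In $D$ the map $u$ is smooth, with $|u|\leq Cd$ and $|\nabla u|\leq C$. Its extension by zero is therefore Lipschitz, and $\nabla u=0$ a.e.\ outside $D$. For $Q\in\Wh_\sigma$ we have $\nabla g_{\sigma,1}=\mathrm e_1$ at $x_Q$ and $\nabla g_{\sigma,1}=0$ on $\partial B_Q(4n)$. Every neighbourhood of a point of $\partial D$ contains a ball $B_Q(5n)$, so $\Sing u=\partial D$.

It remains to find an integrand that vanishes on
\[
K:=\{0\}\cup\{\nabla u_D(x):\ D\text{ is $\kappa$-John at infinity},\ x\in D\}.
\]

\medskip\noindent
\textit{Step 2. The set $\widehat K$.} The matrix $\nabla u(x)$ depends on the functions $h_\sigma$ only through their derivatives of order at most two at $x$. By a \textbf{state} we mean a triple $(D,x,J)$, where $x\in D$ and $J=(J_\sigma)_\sigma$ is a family of polynomials of degree at most two, such that $J_\sigma$ satisfies \eqref{massive} at the point $x$ and
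\[
\varrho(x)^{k-1}|\nabla^k(J_\sigma-h_\sigma)(x)|<\delta_0:=\frac{c_0}{4C_1}\qquad\text{for }k=0,1,2 .
\]
The \textbf{matrix of the state} is obtained from $\nabla u_D(x)$ by replacing each $h_\sigma$ with $J_\sigma$. This does not affect the rows (I) and (II). Let $\widehat K$ consist of $0$ and the matrices of all states. It is a bounded set containing $K$.

If $x\in B_Q(5n)$ with $Q\in\Wh$, we describe the state by the coordinates $(\pi,\xi,\jj)$. Here $\pi$ is the pattern of $Q$, $\xi=\xi_Q(x)$, and $\jj=(\jj^0_\sigma,\jj^1_\sigma,\jj^2_\sigma)_\sigma$ lists the value, gradient and Hessian at $\xi$ of $J_\sigma(x_Q+\ell_Q\,\cdot)/\ell_Q$.

Apart from $h_\sigma$, all the functions constructed above are given by rules that commute with translations and dilations. On $B_Q(6n)$ these rules involve only the positions and colours of cubes centred in $B_Q(50n)$, as one sees from \eqref{sizes} and the radii of the supports. Hence the matrix of the state has the form
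\begin{equation}\label{Theta}
\Theta_\pi(\xi,\jj),
\end{equation}
where $\Theta_\pi$ is smooth for $|\xi|<6n$, affine in $\jj$, and depends only on $\pi$. For the same reason the coefficients $a,a_\sigma$ on $B(0,6n)$ depend only on $\pi$, and the equation at $x$ reads
\begin{equation}\label{trace}
\tr\jj^2_\sigma=\frac{\jj^0_\sigma-a_{\pi,\sigma}(\xi)}{a_\pi(\xi)^2}.
\end{equation}
There are finitely many patterns, so the expression \eqref{Theta} and the right hand side of \eqref{trace} are uniformly Lipschitz for $|\xi|\leq5n$ and bounded $\jj$. Finally, by Lemma \ref{decode} and the choice of $\delta_0$, the coordinates of two states with respect to cubes of the same colour satisfy
\begin{equation}\label{gap}
\pi\neq\pi'\quad\Longrightarrow\quad|\jj^0-(\jj')^0|\geq c_0/2 .
\end{equation}

\medskip\noindent
\textit{Step 3. Verification of hypothesis} (a). If $x\in Q\in\Wh_\tau$, then $\nabla g_{\tau,1}(x)=\mathrm e_1$. So the matrix of every state has norm at least $1$, and for $r<1$ we can take $\Gamma_0\equiv0$.

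Now let $A=\nabla u_D(x)$, where $x\in Q\in\Wh_\tau$ and $Q$ has pattern $\pi$. For a matrix $B$ near $A$, we use the rows of $B$ to define
\[
\xi_i(B):=\tfrac12\langle\xi_i^2\rangle_\tau\cdot\mathrm e_i,\qquad
\jj^1_\sigma(B):=\langle H_\sigma\rangle_\tau,\qquad
\jj^0_\sigma(B):=\bigl(\langle\xi_1H_\sigma\rangle_\tau-\xi_1(B)\langle H_\sigma\rangle_\tau\bigr)\cdot\mathrm e_1 .
\]
Let $\jj^2_\sigma(B)$ be the symmetric matrix whose trace is given by \eqref{trace} and whose trace-free part is the trace-free symmetric part of the matrix with rows $\langle\partial_iH_\sigma\rangle_\tau$. Put
\[
\Gamma_A(B):=\Theta_\pi(\xi(B),\jj(B)).
\]
By \eqref{plateau}, for $B=A$ these formulas return $\xi_Q(x)$ and the derivatives of $H_{\sigma,Q}$ at that point. If $|B-A|<r$, then $\xi(B)$ is within $Cr$ of $\xi_Q(x)$. By the $C^3$ bound, $\jj(B)$ is within $Cr$ of the derivatives of the functions $H_{\sigma,Q}$ at $\xi(B)$. Hence, for a small $r$ independent of $A$, the map $\Gamma_A$ is smooth on $B(A,r)$ and takes values in $\widehat K$.

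Suppose that $B=\nabla u_{D'}(x')$ lies in $B(A,r)$. Then $\nabla g_{\tau,1}(x')\neq0$, so $x'\in B_{Q'}(4n)$ for a cube $Q'\in\Wh(D')$ of colour $\tau$. By \eqref{plateau}, the quantities $\xi(B)$, $\jj^0(B)$ and $\jj^1(B)$ are the true coordinates with respect to $Q'$. If $r$ is small, \eqref{gap} shows that $Q'$ has pattern $\pi$. The true Hessians then satisfy \eqref{trace}, so they equal $\jj^2(B)$. Therefore $\Gamma_A(B)=B$.

\medskip\noindent
\textit{Step 4. Concentration on one colour.} We turn to hypothesis (b). Let $X$ be a random matrix in $\widehat K$, and choose a state for each of its nonzero values. We denote the rows (I) and (II) of $X$ by $\nabla g_{\sigma,i}$, $\nabla f_{\sigma,i}$ and $\nabla f^\tau_{\sigma,i}$. Let
\[
\theta:=|\cov X|,\qquad p_0:=\PP(X\neq0).
\]
Since $\var X\leq Cp_0$, we may assume that $\theta<c_1p_0$ for a small constant $c_1$. In this step we find a colour $\tau$ for which the event $\mathcal Z:=\{X\neq0,\ x\in Z_\tau\}$ satisfies
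\begin{equation}\label{concentration}
1-\PP(\mathcal Z)\leq C\theta .
\end{equation}

Write $[v,w]_i:=v_iw_{i+1}-v_{i+1}w_i$, with indices modulo $n$. Since $\nabla g_{\sigma,i+1}=\mathrm e_{i+1}$ on the support of $\chi_\sigma$, we have
\begin{equation}\label{jacobians}
\sum_{\sigma,i}[\nabla f_{\sigma,i},\nabla g_{\sigma,i+1}]_i=\dv\alpha,\qquad
\sum_{\sigma,i}[\nabla f^\tau_{\sigma,i},\nabla g_{\sigma,i+1}]_i=\dv\alpha^\tau .
\end{equation}
Moreover, any two rows $Y,Y'$ of $X$ satisfy
\begin{equation}\label{rows}
|\E(Y\wedge Y')-\E Y\wedge\E Y'|\leq\theta .
\end{equation}
Taking expectations in the first identity of \eqref{jacobians}, we find
\[
p_0\leq\sum_{\sigma,i}|\E\nabla f_{\sigma,i}\wedge\E\nabla g_{\sigma,i+1}|+C\theta .
\]
If $c_1$ is small, there are therefore $\tau$ and $k$ such that $v:=\E\nabla f_{\tau,k}$ and $w:=\E\nabla g_{\tau,k+1}$ satisfy $|v\wedge w|\geq cp_0$. On the other hand, $|v|,|w|\leq C\,\PP(\mathcal Z)\leq Cp_0$. It follows that $p_0\geq c$, and then that
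\[
|v\wedge w|\geq c,\qquad\PP(\mathcal Z)\geq c .
\]

By \eqref{alphatau}, each $f^\tau_{\sigma,i}$ vanishes near the supports of $f_{\tau,k}$ and $g_{\tau,k+1}$ in $D$. So \eqref{rows} shows that $y:=\E\nabla f^\tau_{\sigma,i}$ satisfies $|y\wedge v|,|y\wedge w|\leq\theta$. The triangle inequality for the sine of the angle between lines states that
\[
|y|\,|v\wedge w|\leq|w|\,|y\wedge v|+|v|\,|y\wedge w| ,
\]
and hence $|\E\nabla f^\tau_{\sigma,i}|\leq C\theta$. We now take expectations in the second identity of \eqref{jacobians}. Using \eqref{alphatau} and \eqref{rows}, we obtain
\[
\PP(X\neq0,\ x\notin Z_\tau)\leq C\theta .
\]
Outside this event, the rows $\langle\xi_1\rangle_\tau,\langle\xi_2\rangle_\tau$ equal $\mathbf 1_{\mathcal Z}\mathrm e_1,\mathbf 1_{\mathcal Z}\mathrm e_2$. By \eqref{covP} and \eqref{rows}, $\PP(\mathcal Z)(1-\PP(\mathcal Z))\leq C\theta$, which proves \eqref{concentration}.

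\medskip\noindent
\textit{Step 5. The variance estimate.} Outside $\mathcal Z$, we replace $X$ by the matrix of one fixed state with $x\in Z_\tau$. By \eqref{covP} and \eqref{concentration}, this changes $\var X$ and $\cov X$ by at most $C\theta$. Thus we may assume that
\[
X=\Theta_\pi(\xi,\jj),\qquad|\cov X|\leq C\theta,
\]
where $(\pi,\xi,\jj)$ are random coordinates with respect to cubes of colour $\tau$. We estimate these coordinates in turn, using \eqref{plateau}.

For $k\neq i$, the rows $\langle\xi_i^2\rangle_\tau=2\xi_i\mathrm e_i$ and $\langle\xi_i\xi_k\rangle_\tau=\xi_k\mathrm e_i+\xi_i\mathrm e_k$ are linear in $\xi$, and their minor in the columns $i,k$ is $2\xi_i^2$. Hence
\[
\var\xi\leq C\theta .
\]

Next let $q$ be $H_\sigma$ or one of the $\partial_iH_\sigma$, with value and gradient read from $\jj$. Let $Y$ be the $2\times n$ matrix with rows
\[
\langle\xi_kq\rangle_\tau-(\E\xi_k)\langle q\rangle_\tau=q\,\mathrm e_k+(\xi_k-\E\xi_k)\nabla q,\qquad k=1,2 .
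\]
These are fixed linear combinations of rows of $X$ with bounded coefficients, so $|\cov Y|\leq C\theta$. The matrix $Y'$ with rows $q\,\mathrm e_1,q\,\mathrm e_2$ satisfies $\|Y-Y'\|^2\leq C\theta$, $|\cov Y'|=\var q$ and $\var Y'=2\var q$. By \eqref{covL2}, $\var q\leq C\theta+C(\theta\var q)^{1/2}$. Consequently,
\[
\var\jj^0+\var\jj^1\leq C\theta .
\]

Let $(\pi',\xi',\jj')$ be an independent copy of $(\pi,\xi,\jj)$. By \eqref{gap} and Chebyshev's inequality, $\PP(\pi\neq\pi')\leq C\theta$. Comparing \eqref{trace} for the two copies, we deduce that $\var(\tr\jj^2_\sigma)\leq C\theta$. Every symmetric matrix $S$ satisfies
\[
|S|^2=(\tr S)^2-2\sum_{i<k}(S_{ii}S_{kk}-S_{ik}S_{ki}).
\]
We apply this to $S=\jj^2_\sigma-\E\jj^2_\sigma$. The rows of $\jj^2_\sigma$ are the rows $\langle\partial_iH_\sigma\rangle_\tau$ of $X$, so the expectation of the sum is bounded by $C\theta$ in absolute value. Hence $\var\jj^2\leq C\theta$.

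Finally, with $X':=\Theta_{\pi'}(\xi',\jj')$,
\[
2\var X=\E|X-X'|^2\leq C\bigl(\var\xi+\var\jj+\PP(\pi\neq\pi')\bigr)\leq C\theta .
\]
This is hypothesis (b). Proposition \ref{PropWell} provides $F\geq0$ with $F=0$ on $K$, so that $F(\nabla u_D)=0$ a.e.\ for every $D$. The proof of Theorem \ref{ThmA} is complete.\qed

\section{A structure theorem for the singular set}\label{SecStructure}

We now prove that the minimality of a Lipschitz map restricts its singular set in a way that porosity does not detect.

\begin{theorem}\label{ThmB}
Let $F$ satisfy $\mathrm{(H0)}$--$\mathrm{(H2)}$ and let $u$ be a Lipschitz minimizer in $\Omega$. Let $\Sigma^*$ be the set of those $x\in\Sing u$ for which the restriction of $u$ to some hyperplane through $x$ is differentiable at $x$. Then $\Sigma^*$ is countably $(n-1)$-rectifiable and $\Sing u\setminus\Sigma^*$ is purely $(n-1)$-unrectifiable.
\end{theorem}

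\begin{remark}\label{RemDisjoint}
The measure $\mathcal H^{n-1}$ is $\sigma$-finite on a countable union of Lipschitz graphs. Hence, in any family of pairwise disjoint Lipschitz graphs, at most countably many meet $\Sing u$ in a set of positive $\mathcal H^{n-1}$-measure. In particular, $\Sing u$ contains no set $[0,1]^{n-1}\times E$ with $E$ uncountable. For $n=2$ this rules out the Sierpi\'nski carpet, which is uniformly porous. By Corollary \ref{CorA} and Remark \ref{RemExamples}, neither part of the decomposition can be omitted.
\end{remark}

The proof rests on two observations. A minimizer cannot oscillate between two parallel hyperplanes on which it is affine. At a point of $\Sigma^*$, however, it must oscillate at all small scales on one side of the hyperplane. Throughout this section $L$ is a bound for the Lipschitz constants and $\varepsilon_0$ is given by Lemma \ref{known}.

\begin{lemma}\label{slab}
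There is $\eta\in(0,\frac14)$, depending on $F$ and $L$, with the following property. Let $v$ be an $L$-Lipschitz minimizer in $B(0,2/\eta)$, and let $z,\nu,\nu'$ be unit vectors with $|\nu-\nu'|\leq\eta$ and $z\cdot\nu\geq\frac14$. Assume that on each of the sets
\[
\nu^\perp\cap B(0,1/\eta)\qquad\text{and}\qquad(z+(\nu')^\perp)\cap B(z,1/\eta)
\]
the map $v$ differs from some affine map by at most $\eta$. Then $\beta^\nu(v,0,\frac14)<\varepsilon_0/2$.
\end{lemma}

\begin{proof}
Otherwise we let $\eta\to0$ and use Lemma \ref{known}(i). We obtain a minimizer $v$ in $\R^n$ that is affine on each boundary hyperplane of a slab $O=\{0<y\cdot\nu<h\}$ with $h\geq\frac14$, and that satisfies $\beta^\nu(v,0,\frac14)\geq\varepsilon_0/2$.

Since $v(y+h\nu)-v(y)$ is bounded, the tangential gradients on the two hyperplanes coincide. So $v$ agrees on $\partial O$ with a single affine map $a$. Let $e(r)$ be the integral of $|\nabla v-\nabla a|^2$ over $O\cap B(0,r)$. Lemma \ref{known}(ii) and Poincar\'e's inequality in the direction $\nu$ give $e(r)\leq Cr^{-2}e(3r)$ for $r\geq h$. We apply this $n$ times and use $e(r)\leq Cr^n$ to find $e(r)\leq Cr^{-n}$. As $e$ is nondecreasing, it vanishes. Thus $v=a$ in $O$, which is a contradiction.
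\end{proof}

\begin{lemma}\label{oneside}
Let $x\in\Sing u$, let $u$ be $L$-Lipschitz near $x$, and assume that its restriction to $x+\nu^\perp$ is differentiable at $x$. Then, after replacing $\nu$ by $-\nu$ if necessary,
\[
\liminf_{r\to0}\beta^\nu(u,x,r)\geq\varepsilon_0 .
\]
\end{lemma}

\begin{proof}
Every blow-up of $u$ at $x$ is a minimizer that is affine on $\nu^\perp$. With $C,\gamma$ as in Lemma \ref{known}(iv), fix $t\in(0,1)$ such that $Ct^\gamma<\varepsilon_0$. For all sufficiently small $r$ we have
\begin{equation}\label{persist}
\beta^\nu(u,x,r)\leq\varepsilon_0\quad\Longrightarrow\quad\beta^\nu(u,x,tr)\leq\varepsilon_0 .
\end{equation}
Indeed, otherwise some blow-up $v$ would satisfy $\beta^\nu(v,0,1)\leq\varepsilon_0\leq\beta^\nu(v,0,t)$, contrary to Lemma \ref{known}(iv).

Suppose that $\liminf_{r\to0}\beta^\nu(u,x,r)<\varepsilon_0$. By \eqref{persist} there is $r_0$ such that $\beta^\nu(u,x,t^kr_0)\leq\varepsilon_0$ for all $k\geq0$. So for every blow-up $v$ and every $R>0$ there is $R'\in[R,R/t]$ with $\beta^\nu(v,0,R')\leq\varepsilon_0$. Applying Lemma \ref{known}(iv) and letting $R\to\infty$, we see that $v$ is affine in $\{y\cdot\nu>0\}$.

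If the same happens for $-\nu$, then a blow-up $v$ has constant gradients $A$ and $A+b\otimes\nu$ in the two half-spaces. The Euler--Lagrange equation gives $(F'(A+b\otimes\nu)-F'(A))\nu=0$. We multiply by $b$ and use the strict Legendre--Hadamard condition, which follows from (H2), to conclude that $b=0$. Hence $v$ is affine, and Lemma \ref{known}(iii) shows that $x\notin\Sing u$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
It is enough to argue in a ball $B\Subset\Omega$, in which $u$ is $L$-Lipschitz. Let $\eta$ be given by Lemma \ref{slab}. For a unit vector $\nu_0$ and $\rho>0$, let $S(\nu_0,\rho)$ be the set of points $x$ with $B(x,2\rho)\subseteq B$ for which there are a unit vector $\nu$ with $|\nu-\nu_0|\leq\eta/2$ and a matrix $A$ such that
\begin{align*}
|u(x+y)-u(x)-Ay|&\leq\eta^2|y|&&\text{for }y\in\nu^\perp,\ |y|\leq\rho,\\
\beta^\nu(u,x,r)&\geq\varepsilon_0/2&&\text{for }0<r\leq\rho .
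\end{align*}
By Lemma \ref{oneside}, countably many of these sets cover $\Sigma^*\cap B$.

Let $x,x'\in S(\nu_0,\rho)$, with associated vectors $\nu,\nu'$, and assume that $0<r:=|x'-x|\leq\eta\rho$. If $(x'-x)\cdot\nu_0\geq r/2$, then Lemma \ref{slab} applies to $v(y):=u(x+ry)/r$ and $z:=(x'-x)/r$. It yields $\beta^\nu(u,x,r/4)<\varepsilon_0/2$, which is false. Since the roles of $x$ and $x'$ can be exchanged,
\[
|(x'-x)\cdot\nu_0|\leq\tfrac12|x'-x| .
\]
Every subset of $S(\nu_0,\rho)$ of diameter at most $\eta\rho$ is therefore contained in a Lipschitz graph over $\nu_0^\perp$. This proves the first assertion.

For the second, consider a Lipschitz graph, which in suitable coordinates is $\{(y,g(y))\}$. By Rademacher's theorem, both $g$ and $y\mapsto u(y,g(y))$ are differentiable at almost every $y$ with $(y,g(y))\in\Omega$. Since $u$ is locally Lipschitz, its restriction to the tangent hyperplane is differentiable at the corresponding point. Hence $\mathcal H^{n-1}$-almost every singular point on the graph belongs to $\Sigma^*$.
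\end{proof}

\section{Random Cantor sets and convex integrands}\label{SecConvex}

In view of the dimension bound in the convex case, one might expect Corollary \ref{CorA} to hold for convex integrands with $n-2$ in place of $n-1$. We show here that this is false. The reason is that smooth boundary data determine the minimizer in a stable way, and there are too few such data.

Fix an integer $b\geq2$. Starting from $[0,1]^n$, we divide each selected cube into $b^n$ equal closed cubes and select an ordered pair of distinct ones, uniformly at random and independently of all other choices. Generation $j$ consists of $2^j$ cubes of side $b^{-j}$. The limit set $\Sigma_b$ is compact, meets every selected cube, and satisfies $\dim_{\mathrm A}\Sigma_b\leq\log2/\log b$.

\begin{theorem}\label{ThmC}
Almost surely, $\Sigma_b$ has the following property. If $N\geq1$, $F\in C^\infty(\R^{N\times n})$ is uniformly convex, and $u$ is a Lipschitz minimizer in an open set containing $\Sigma_b$, then $\Sing u\neq\Sigma_b$.
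\end{theorem}

\begin{proof}
Given $N$, fix an integer $k\geq2$ such that
\begin{equation}\label{choicek}
b^{Nn^2/(2k)}<2^{1/n}.
\end{equation}
Let $U$ be a finite union of balls with rational centres and radii, and let $L$ be a positive integer. Denote by $\mathcal U$ the class of triples $(F,g,u)$ such that:
\begin{itemize}
\item $F$ is smooth, $F''\geq L^{-1}I$ and $\|F'\|_{C^k(\{|z|\leq L\})}\leq L$;
\item $\|g\|_{C^{k+1}(\R^n)}\leq L$ and $u-g\in\W^{1,2}_0(U,\R^N)$;
\item $|\nabla u|\leq L$ and $\dv F'(\nabla u)=0$ in $U$, and $\dist(\Sing u,\partial U)\geq1/L$.
\end{itemize}
A minimizer is smooth outside its singular set. So, if that set is compact, a restriction of the minimizer belongs to one of these countably many classes. It is therefore enough to fix $\mathcal U$ and to show that, almost surely, $\Sigma_b$ is not the singular set of any of its members. Constants may now depend on $\mathcal U$.

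\medskip\noindent
\textit{Step 1. Counting minimizers.} Let $(F,g,u)$ and $(\tilde F,\tilde g,\tilde u)$ belong to $\mathcal U$. We test both equations with $(u-g)-(\tilde u-\tilde g)$ and use uniform convexity to get
\[
\|\nabla u-\nabla\tilde u\|_{\LL^2(U)}\leq C\Bigl(\sup_{|z|\leq L}|F'(z)-\tilde F'(z)|+\sup_U|\nabla g-\nabla\tilde g|\Bigr).
\]
By a theorem of Kolmogorov and Tikhomirov \cite{KT}, a bounded set of $C^k$ functions on a ball of $\R^m$ can be covered by $\exp(C\varepsilon^{-m/k})$ sets of diameter $\varepsilon<1$ in the supremum norm. Hence there is a subfamily $\mathcal U_\varepsilon\subseteq\mathcal U$, with at most $\exp(C\varepsilon^{-Nn/k})$ members, whose gradients are $\varepsilon$-dense in $\LL^2(U)$ among those of $\mathcal U$.

\medskip\noindent
\textit{Step 2. Locating the singular set.} We use two classical facts about uniformly elliptic systems \cite{Giaquinta}. The members of $\mathcal U$ are uniformly bounded in $\W^{2,2}$ on $\{x\in U:\dist(x,\partial U)>1/(2L)\}$. Also, there is $\varepsilon_1>0$ such that, for every member $u$,
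\[
\inf_{A\in\R^{N\times n}}\|\nabla u-A\|_{\LL^2(B(x,r))}\geq2\varepsilon_1r^{n/2}\qquad\text{if }x\in\Sing u,\ r<1/L .
\]
Let $r=b^{-j}<1/(2L)$ and $\varepsilon:=\varepsilon_1r^{n/2}$. If $\tilde u$ is a member of $\mathcal U_\varepsilon$ with $\|\nabla u-\nabla\tilde u\|_{\LL^2(U)}\leq\varepsilon$, then Poincar\'e's inequality gives
\begin{equation}\label{bigHessian}
\int_{B(x,r)}|\nabla^2\tilde u|^2\dy\geq c\,r^{n-2}
\end{equation}
for every $x\in\Sing u$. Let $\mathcal S(\tilde u)$ be the family of closed grid cubes of side $r$ that contain a point $x\in U$ satisfying $\dist(x,\partial U)\geq1/L$ and \eqref{bigHessian}. By the $\W^{2,2}$ bound, $\mathcal S(\tilde u)$ has at most $Cr^{2-n}$ elements. If $\Sing u=\Sigma_b$, then all the cubes of generation $j$ belong to $\mathcal S(\tilde u)$.

\medskip\noindent
\textit{Step 3. The probability estimate.} Fix $\tilde u$ and let $i$ be the integer part of $j/n$. Each cube of generation $i$ contains at least $r^{1-n}$ grid cubes of side $r$. For large $j$, at most half of them belong to $\mathcal S(\tilde u)$. We condition on generation $i$ and follow, from each of its $2^i$ cubes, the first selected subcube down to generation $j$. The resulting cubes are independent, and each is uniformly distributed within its ancestor. The probability that all of them lie in $\mathcal S(\tilde u)$ is thus at most $2^{-2^i}$.

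Summing over $\mathcal U_\varepsilon$, the event in question is contained in one of probability at most
\[
\exp\bigl(Cb^{\,jNn^2/(2k)}\bigr)\,2^{-2^{j/n-1}} .
\]
By \eqref{choicek}, this tends to zero as $j\to\infty$.
\end{proof}

\section{The sharp threshold for arbitrary singular sets}\label{SecThreshold}

Taken together, the preceding theorems determine when a bound on the dimension is enough for a compact set to be a singular set.

\begin{theorem}\label{ThmD}
Let $n\geq2$ and $0\leq s<n$. The following are equivalent:
\begin{itemize}
\item[(i)] every compact $\Sigma\subset\R^n$ with $\dim_{\mathrm A}\Sigma\leq s$ is the singular set of a Lipschitz minimizer for some integrand satisfying $\mathrm{(H0)}$--$\mathrm{(H2)}$;
\item[(ii)] the same holds with integrands that are also smooth and strongly polyconvex;
\item[(iii)] $s<n-1$.
\end{itemize}
If the integrand is required to be smooth and uniformly convex, then $\mathrm{(i)}$ fails for every $s>0$.
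\end{theorem}

\begin{proof}
Corollary \ref{CorA} shows that (iii) implies (ii), the empty set being the singular set of an affine map. Clearly (ii) implies (i).

To see that (i) implies (iii), consider the uncountable compact set
\[
E:=\Bigl\{\sum_{k\geq1}\epsilon_k2^{-k^2}:\ \epsilon_k\in\{0,1\}\Bigr\}.
\]
At most $1+(\log_2(R/r))^{1/2}$ of the numbers $2^{-k^2}$ lie between $r$ and $R$. So the part of $E$ in an interval of length $R$ can be covered by $C\,2^{(\log_2(R/r))^{1/2}}$ intervals of length $r$. It follows that $\dim_{\mathrm A}([0,1]^{n-1}\times E)=n-1$. By Remark \ref{RemDisjoint}, this set is not even contained in the singular set of a Lipschitz minimizer.

The last assertion follows from Theorem \ref{ThmC}, with $b$ so large that $\log2/\log b\leq s$.
\end{proof}

\end{document}
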